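\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{Existence of knotted vortex rings in Beltrami flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q31, 35Q35, 37J40}
\keywords{Knotted vortices, Beltrami fields, Grad-Shafranov equation}

\begin{abstract}
We construct Beltrami fields in $\R^3$ that tend to a prescribed non-zero constant at infinity and whose vorticity is supported exactly on a knotted solid torus, or on linked solid tori. They are finite energy traveling waves of the 3d Euler equations without axial symmetry. The proportionality factor is Lipschitz, and all but countably many of its level sets consist of nested invariant tori of the same knot type.
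\end{abstract}

\maketitle

\section{Introduction}

An ideal fluid filling the space obeys the Euler equations
\begin{equation*}
v_t+v\cdot\nabla v+\nabla q=0,\quad \nabla\cdot v=0,\quad x\in\R^3,\ t>0. \tag{1.1}
\end{equation*}
A traveling wave is a solution $v=u(x+u_\infty t)-u_\infty$ vanishing at infinity. We look for waves whose profile $u$ is a \textit{Beltrami field}, i.e.
\begin{equation*}
\nabla\times u=fu,\quad \nabla\cdot u=0\quad\text{in }\R^3,\qquad u\to u_\infty\quad\text{as }|x|\to\infty. \tag{1.2}
\end{equation*}
The factor $f$ is constant along vortex lines. The question of this paper is which shapes the support of the vorticity can take when it is compact. Kelvin \cite{Kelvin} conjectured that vortices of permanent form can be knotted and linked, and J. J. Thomson \cite{Thomson} studied formally several filaments winding around a large circle.

Axisymmetric solutions of (1.2) with discontinuous factors go back to Chandrasekhar \cite{Ch} and Turkington \cite{Tu}. Abe \cite[Theorem 1.1]{Abe} obtained, for every $u_\infty\neq0$, axisymmetric solutions $u\in C^1$ with vorticity supported on a solid torus and a continuous factor whose level sets are nested invariant tori. Cao and Zhan \cite{CZ} constructed thin rings for a large class of factors. See also \cite{RS} for smooth rings with swirl near Hill's vortex. All these rings are unknotted, because of their symmetry. It is remarked in \cite{Abe} that realizing Kelvin's conjecture with a non-constant factor may be delicate, since most functions $f$ admit no Beltrami field \cite{EP16}.

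Knots are known in two other settings. Enciso and Peralta-Salas \cite{EP15} realized every link by vortex tubes of a Beltrami field with a constant factor. The vorticity of such a field is supported on all of $\R^3$, and its energy is infinite. In bounded domains, there are non-symmetric equilibria with piecewise constant factors and vortex sheets \cite{BL}, \cite{ELP}. Smooth non-symmetric steady flows with nested Bernoulli surfaces were found recently by G\'omez-Serrano, Liehr and Taylor \cite{GLT} and Landreman \cite{La}, and in solid tori of any knot type by Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. These flows are not matched to an irrotational flow in the whole exterior.

We show that (1.2) has solutions whose vorticity is supported on a knot or a link. To our knowledge, no non-axisymmetric solution of (1.2) with compactly supported vorticity was known. Let $T(p,n)$ denote the $(p,n)$ torus link, identified with its mirror image. It has $\gcd(p,n)$ components, and is a non-trivial knot for coprime $p,n\geq2$. A \textit{tube of type} $T(p,n)$ is a closed tubular neighborhood of such a link with $C^\infty$ boundary.

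%thm1.1
\begin{thm}
Let $p\geq2$ be an integer and $0<\delta<1$. There exists $n_0$ such that for every $n\geq n_0$ and every $u_\infty\neq0$, the problem (1.2) has a solution $u\in C^{1,1}(\R^3)$ with $u-u_\infty\in L^2(\R^3)$ and a Lipschitz factor $f\geq0$ satisfying the following, where $k_0=\max f$.

\noindent
(i) The support of $\nabla\times u$ is a tube of type $T(p,n)$.

\noindent
(ii) The sets $\{f\geq k\}$, $0<k\leq k_0$, are nested invariant tubes of type $T(p,n)$. All vortex lines on their boundaries are quasi-periodic.

\noindent
(iii) For all but countably many $k\in(0,k_0)$, the level set $f^{-1}(k)$ is the boundary of $\{f\geq k\}$, i.e. a union of $\gcd(p,n)$ smooth invariant tori. These tori fill at least the fraction $1-\delta$ of the volume of the support.
\end{thm}

Theorem 1.1 removes the axial symmetry from the existence theorem of \cite{Abe}, and realizes knotted and linked vortices by Beltrami traveling waves. Both mirror images occur, since a reflection only changes the sign of $f$. We do not obtain every link type; for instance, the trefoil is not covered. Nor do we obtain smooth factors, which exist in the axisymmetric case. Our factor is constant on a thin core and on countably many shells.

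The proof starts from $p$ stationary helical tubes and bends them into a ring made of $n$ periods. The helices are an equilibrium of the filament model of Klein, Majda and Damodaran \cite{KMD}. Helical Euler flows that are not Beltrami have been constructed near filaments in \cite{DDMW}, \cite{GM}, \cite{CW}. Bending may destroy the resonant tori. We therefore let $f$ vary only on a Cantor set of Diophantine tori, as proposed for the pressure by Grad \cite{Grad}, cf. \cite{KH}. Integration across the tori compensates for the small divisors, as in velocity averaging \cite{GLPS}, and the linearized problem becomes Fredholm.

The main difficulty is its kernel, because a Beltrami tube can carry stationary waves. We show that each fixed Fourier mode is non-degenerate for sufficiently thin tubes. An analytic continuation in the factor then transfers this property, for all modes at once, to tubes of one fixed thickness.

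Section 2 constructs the helical tubes, and Section 3 treats a fixed mode. Section 4 bends non-degenerate tubes. Section 5 carries out the continuation and proves Theorem 1.1.

\section{The Grad-Shafranov equation}

\subsection{Helical flows}
We fix $p$ and $\delta$, and write $x=(y,x_3)$ with $y=re^{i\varphi}\in\mathbb{C}=\R^2$. For $\sigma>0$ we set
\[
\ell=\frac{2\pi}{p\sigma},\quad M=\R^2\times\R/\ell\mathbb{Z},\quad S_tx=(e^{-i\sigma t}y,x_3+t),\quad Z=(-i\sigma y,1),
\]
and $\kappa=e^{-2\pi i/p}$. An object on $M$ is \textit{helical} if it is invariant under the flow $S_t$ of $Z$. Helical functions are identified with functions on the plane $x_3=0$ invariant under $y\mapsto\kappa y$. A vector field is \textit{symmetric} if $u(\iota x)=-\iota u(x)$ for $\iota=\mathrm{diag}(1,-1,-1)$. For $\omega$ compactly supported in $M$, we denote by
\[
\mathbf{B}\omega(x)=\frac1{4\pi}\int_{\R^3}\frac{\omega(x')\times(x-x')}{|x-x'|^3}\dd x'
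\]
the Biot-Savart integral of its periodic extension. It converges absolutely and is $O(r^{-1})$. It is $O(r^{-2})$ if $\int_M\omega=0$.

A helical divergence-free field has potentials $\Psi$, $\Gamma$ given by $Z\times u=\nabla\Psi$ and $Z\cdot u=\Gamma$. With $\nabla^\perp=(\partial_{y_2},-\partial_{y_1})$,
\begin{equation*}
u=\frac{\nabla\Psi\times Z+\Gamma Z}{|Z|^2}=(\nabla^\perp\Psi,0)+u_3Z,\qquad u_3=\frac{\Gamma-\sigma y\cdot\nabla_y\Psi}{|Z|^2}. \tag{2.1}
\end{equation*}
It is symmetric if $\Psi$ and $\Gamma$ are even in $y_2$. Since $\nabla\times(Z/|Z|^2)=-2\sigma Z/|Z|^4$, the vorticity $\omega=\nabla\times u$ satisfies
\begin{equation*}
Z\times\omega=\nabla\Gamma,\qquad \frac{Z\cdot\omega}{|Z|^2}=-\mathcal{L}\Psi-\frac{2\sigma\Gamma}{|Z|^4},\qquad \mathcal{L}=\frac1r\partial_r\frac{r}{|Z|^2}\partial_r+\frac1{r^2}\partial_\varphi^2. \tag{2.2}
\end{equation*}
Hence $\omega=\Gamma'(\Psi)u$ if $\Gamma=\Gamma(\Psi)$ and the helical Grad-Shafranov equation \cite{JOKF} holds:
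\begin{equation*}
-\mathcal{L}\Psi=|Z|^{-2}\Gamma\Gamma'+2\sigma|Z|^{-4}\Gamma. \tag{2.3}
\end{equation*}

Let $u\in C^1$ be helical, symmetric and divergence-free. Consider a family of small regular closed level curves $\{\Psi=l\}$ crossing the positive $y_1$-axis. By (2.1), each curve generates an invariant torus. Let $2\pi\mu$ be the period of $\nabla^\perp\Psi$ on the curve, and define the \textit{rotation number}
\[
s=\frac{\sigma}{2\pi}\oint_{\Psi=l}\frac{u_3}{|\nabla_y\Psi|}|\mathrm{d}y|.
\]
If $\mathrm{d}s/\mathrm{d}l\neq0$, we label the tori by $s$. With the flow $\varphi_t$ of $u$ and the outer intersection $y_s$ of the curve with the $y_1$-axis, we set
\begin{equation*}
\Phi(s,\theta)=S_{(\theta_2-s\theta_1)/\sigma}\,\varphi_{\mu\theta_1}(y_s,0),\qquad\theta\in\T^2=(\R/2\pi\mathbb{Z})^2. \tag{2.4}
\end{equation*}
For $D=\partial_{\theta_1}+s\partial_{\theta_2}$, we have
\begin{equation*}
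D\Phi=\mu\,u\circ\Phi,\qquad\sigma\partial_{\theta_2}\Phi=Z\circ\Phi,\qquad\Phi(s,-\theta)=\iota\Phi(s,\theta). \tag{2.5}
\end{equation*}
By (2.4) and (2.5), $\mu$, $\Phi$ and $\partial_\theta\Phi$ depend continuously in $C^1$ on $u\in C^1$.

\subsection{The Lundquist vortex}
Let $c_0$ be the first zero of the Bessel function $J_0$, $\D$ the unit disk and $G_0(z)=-(2\pi)^{-1}\log|z|$. The cross section of our tubes is modeled on Lundquist's field \cite{Lu}, with the stream function
\[
\Psi_0(z)=\frac{J_0(c_0|z|)}{c_0J_1(c_0)}\quad(|z|\leq1),\qquad\Psi_0(z)=-\log|z|\quad(|z|\geq1).
\]
It satisfies $\Psi_0=c_0^2G_0*(\Psi_0)_+$ and $c_0^2\int(\Psi_0)_+=2\pi$.

%prop2.1
\begin{prop}
If $\nabla\phi\in L^2(\R^2)$ and $\int_\D\phi=0$, then $\int_{\R^2}|\nabla\phi|^2\geq c_0^2\int_\D|\phi|^2$. If equality holds and $\int_\D z_1\phi=\int_\D z_2\phi=0$, then $\phi=0$.
\end{prop}

\begin{proof}
The best constant is the first eigenvalue of the compact problem $-\Delta\phi=k^21_\D\phi$ in this class. In the angular mode $m\geq1$, matching $J_m(k|z|)$ with $|z|^{-m}$ gives $J_{m-1}(k)=0$. The radial mode gives $J_1(k)=0$. The least $k>0$ is $c_0$, and its eigenfunctions are spanned by $\partial_{z_1}\Psi_0$, $\partial_{z_2}\Psi_0$. Finally, $\int_\D z_a\partial_{z_b}\Psi_0=-\delta_{ab}\int_\D\Psi_0$.
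\end{proof}

\subsection{A free-boundary problem}
Take $\Theta_1\in C^\infty(\R)$ with $\Theta_1=0$ on $(-\infty,0]$, $\Theta_1''>0$ on $(0,1)$ and $\Theta_1'=1$ on $[1,\infty)$. For small $\ep>0$, set
\begin{equation*}
\sigma^2\log\frac1\ep=p-1,\quad w=\ep\sigma^2,\quad\Theta(l)=w\Theta_1(l/w),\quad\Gamma(l)=-p\sigma+\lambda\Theta(l). \tag{2.6}
\end{equation*}
We take $\Gamma=\Gamma(\Psi)$ in $p$ small disks near the points $\kappa^m$, and $\Gamma=-p\sigma$ elsewhere. Then (2.3) reads $-\mathcal{L}\Psi=\zeta-2p\sigma^2|Z|^{-4}$, where
\[
\zeta=|Z|^{-2}\Gamma\Gamma'+2\sigma\lambda|Z|^{-4}\Theta(\Psi)
\]
in the disks and $\zeta=0$ elsewhere. Let $G(y,y')$ solve
\[
-\mathcal{L}G=\sum_{m=0}^{p-1}\delta_{\kappa^my'}-\frac{p\sigma^2}{\pi|Z|^4},
\]
with the angular mean $\frac p{2\pi}\big(\frac{\sigma^2}2\min\{r,r'\}^2-\log\max\{r,r'\}\big)$ and with decaying non-radial part. The latter decays exponentially, its modes being multiples of $rK_m'(m\sigma r)$ for $r>r'$. It suffices to solve, in the disk near $y=1$,
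\begin{equation*}
\Psi=c+\int G(\cdot,y')\zeta(y')\dd y',\qquad\int\zeta\dd y=2\pi, \tag{2.7}
\end{equation*}
where the integrals are over this disk and $c$ is a constant.

Define $\hat y=\hat r(r)e^{i\varphi}$ by $\mathrm{d}\hat r/\hat r=|Z|\mathrm{d}r/r$ and $\hat r(1)=1$. Then $\hat y=y+O(\sigma^2)$ in $C^\infty$ near $r=1$.

%prop2.2
\begin{prop}
In a fixed neighborhood of $(1,1)$,
\[
G=a\,G_0(\hat y-\hat y')+G_1,\qquad a=|Z(y)|^{1/2}|Z(y')|^{1/2}(1+a_1).
\]
Here $a_1=O(\sigma^2)$ in $C^\infty$, $a_1$ vanishes to second order on the diagonal, and $G_1\to\sum_{m=1}^{p-1}G_0(y-\kappa^my')$ in $C^\infty$ as $\sigma\to0$.
\end{prop}

\begin{proof}
On functions with zero angular mean, the quadratic form of $-\mathcal{L}$ dominates $\int r^{-2}\Psi^2$ and increases to the Dirichlet form as $\sigma\to0$. Thus $G\to\sum_{m=0}^{p-1}G_0(y-\kappa^my')$ as distributions. The function $G$ is symmetric in $y,y'$. By elliptic regularity, the convergence is smooth away from the poles.

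In the variable $\hat y$, we have $\mathcal{L}\Psi\dd y=\nabla\cdot(|Z|^{-1}\nabla\Psi)\dd\hat y$. The substitution $\Psi=|Z|^{1/2}v$ leads to $-\Delta+V$, where $V$ is analytic and $O(\sigma^2)$ in a fixed complex neighborhood. This operator has a local fundamental solution $(1+a_1)G_0+a_2$ with analytic $a_1,a_2=O(\sigma^2)$, where $1+a_1$ is the Riemann function and $a_1=O(|\hat y-\hat y'|^2)$ \cite[Chapter 5]{Ga}. Subtracting the corresponding fundamental solution from $G$ leaves a solution of an elliptic equation with smooth right-hand side $O(\sigma^2)$ in a fixed disk. Its boundary values converge smoothly in both variables. This gives the convergence of $G_1$.
\end{proof}

\subsection{Existence of helical Beltrami fields}

%thm2.3
\begin{thm}
For all small $\ep$, there is a smooth helical symmetric Beltrami field $u_\ep$ on $M$ of the above form, depending continuously on $\ep$, with $\ep\lambda\to c_0$ as $\ep\to0$. There are real numbers $d\to1$ such that the following holds for $z=(y-d)/\ep$.

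\noindent
(i) $\Psi\to\Psi_0$ in $C^2(|z|\leq2)$. The factor is $\Gamma'(\Psi)$ on the tube generated by $\{|z|\leq2\}$, and is zero elsewhere.

\noindent
(ii) $u_\ep=\mathbf{B}\omega$ and $\int_M\omega_3=2\pi p\ell$. On $x_3=0$, $u_\ep$ converges to $(\nabla^\perp\psi,0)$, $\psi=-\sum_m\log|y-\kappa^m|$, locally uniformly away from the points $\kappa^m$. For a fixed small $r_0$ and $2\ep\leq|y-d|\leq r_0$,
\begin{equation*}
u_\ep=\Big(\frac{i(y-d)}{|y-d|^2},0\Big)+O\Big(1+\frac\sigma{|y-d|}+\frac\ep{|y-d|^2}\Big). \tag{2.8}
\end{equation*}
(iii) The linearization of (2.7) in $(\Psi,c,\lambda)$ is surjective in the class of $C^1$ functions even in $y_2$.
\end{thm}

\begin{proof}
In the proof we use $z=(\hat y-d)/\ep$. This differs from the variable in the statement, with the corresponding center, by $O(\sigma^2)$ in $C^\infty$. Write $\mathrm{d}y=\mathsf{m}\dd\hat y$. For $d$ near $1$, define $\lambda$ by $\ep^2\lambda^2(\mathsf{m}|Z|^{-2})(d)=c_0^2$. Then
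\[
\zeta\dd y=(g(\Psi)+\ep\sigma g_1)\dd z,\qquad g=c_0^2(\Theta-p\sigma/\lambda)\Theta'.
\]
Let $\Psi$ range over even functions in a small neighborhood of $\Psi_0$ in $C^1(|z|\leq2)$. The function $g'(\Psi)$ differs from $c_0^21_{\{\Psi>0\}}$ by $O(1/\sigma)$ on a set of measure $O(w)$. Hence $g(\Psi)\to c_0^2\Psi_+$ in $C^1$ as a map from $(\Psi,d)$ to $L^4$, and $g_1$ is bounded in the same sense.

By Proposition 2.2,
\[
a=|Z(d)|+\tfrac12\ep(\sigma^2d+O(\sigma^4))(z_1+z_1')+O(\ep^2\sigma^2),\qquad\partial_{\hat y_1}G_1(d,d)\to-\frac{p-1}{4\pi d}.
\]
We insert $G_0(\hat y-\hat y')=G_0(z-z')+(2\pi)^{-1}\log(1/\ep)$, use (2.6), and absorb constants into $c$. The first equation of (2.7) becomes the case $\beta=0$ of
\begin{equation*}
\Psi=c+\beta z_1+|Z(d)|\,G_0*g(\Psi)+\ep R_\ep(\Psi,d), \tag{2.9}
\end{equation*}
where, as a map into $C^1(|z|\leq2)$ and together with its first derivatives,
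\[
R_\ep(\Psi,d)\to\frac{p-1}{4\pi}\Big(d-\frac1d\Big)z_1\int c_0^2\Psi_+\dd z.
\]

We solve (2.9), $\int\zeta=2\pi$ and $\int_\D z_1\Psi=0$ for $(\Psi,c,\beta)$. The limit system has the solution $(\Psi_0,0,0)$. Its linearization has index zero, and an element of the kernel satisfies
\[
\phi=c+\beta z_1+c_0^2G_0*(1_\D\phi),\qquad\int_\D\phi=\int_\D z_1\phi=0.
\]
Testing with $1_\D\partial_{z_1}\Psi_0$ gives $\beta=0$. Then $\phi$ attains equality in Proposition 2.1, so $\phi=0$ and $c=0$. The implicit function theorem gives a locally unique solution, which tends to $(\Psi_0,0,0)$ in $C^1$ with respect to $d$.

We differentiate (2.9) in $z_1$ and integrate against $g(\Psi)$. The left-hand side and the convolution contribute zero. Thus
\[
\frac\beta\ep=-\frac{\int g(\Psi)\partial_{z_1}R_\ep}{\int g(\Psi)}\to-\frac{p-1}2\Big(d-\frac1d\Big)\quad\text{in }C^1\text{ with respect to }d.
\]
Hence $\beta$ has a unique simple zero $d(\ep)\to1$. This solves (2.7), and uniqueness gives continuity in $\ep$. The range of the linearization of (2.7) and $(z_1,0)$ span the whole space. Differentiating the family (2.9) in $d$ at fixed $y$ shows that $\beta'(d)(z_1,0)$ is in this range. This proves (iii).

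Since $\ep\sigma w^{-1/2}\to0$, $g(\Psi)$ is bounded in $C^{1/2}$, and (i) follows from the Schauder estimate. We extend $\Psi$ by (2.7) and define $u_\ep$ by (2.1). At infinity, $u_\ep=(p\,iy/r^2,0)$ up to an exponentially small term. So $u_\ep=\mathbf{B}\omega$ by Liouville's theorem, and $\int_M\omega_3=2\pi p\ell$ by Stokes' theorem. The rest of (ii) follows from (2.7), Proposition 2.2 and the convergence of $G$.
\end{proof}

%lem2.4
\begin{lem}[Twist]
For small $\ep$, $\mathrm{d}s/\mathrm{d}l>0$ on the level curves in $\sqrt\delta/2\leq|z|\leq7/4$. On those with $l\leq w$,
\begin{equation*}
s=-(p-1)\sigma^2\ep^2(e^{-2l}+o(1)),\qquad\mu=\ep^2(e^{-2l}+o(1)). \tag{2.10}
\end{equation*}
\end{lem}

\begin{proof}
By (2.1) and $\nabla_y\cdot(y|Z|^{-2})=2|Z|^{-4}$,
\[
s=\frac\sigma{2\pi}\big(\Gamma(l)\tau_1+2\sigma\tau_2\big),\qquad\tau_1=\oint_{\Psi=l}\frac{|\mathrm{d}y|}{|Z|^2|\nabla_y\Psi|},\qquad\tau_2=\int_{\Psi>l}\frac{\mathrm{d}y}{|Z|^4}.
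\]
Let $R$ be the radius of $\{\Psi_0=l\}$. By Theorem 2.3 (i), $\ep^{-2}\tau_1\to2\pi R/|\Psi_0'(R)|$ and $\ep^{-2}\tau_2\to\pi R^2$ in $C^1$.

For $l\leq w$, we have $\Gamma=-p\sigma+O(\sigma^2)$ and $\Gamma'\geq0$. This gives (2.10) and $\mathrm{d}s/\mathrm{d}l\geq2(p-1)\sigma^2\ep^2(e^{-2l}+o(1))>0$. For $l\geq w$, the function $s/(\sigma\ep)$ converges in $C^1$ to $RJ_0(c_0R)/J_1(c_0R)$. This has a negative derivative for $0<R\leq1$, because $tJ_0(t)/J_1(t)=2-\sum_k2t^2/(t_k^2-t^2)$, where $t_k>c_0$ are the positive zeros of $J_1$.
\end{proof}

Let $c_\delta$ be the value of $RJ_0(c_0R)/J_1(c_0R)$ at $R=\sqrt\delta$, and set
\begin{equation*}
I_\ep=[-2(p-1)\sigma^2\ep^2,\ c_\delta\sigma\ep]. \tag{2.11}
\end{equation*}
These intervals increase with $\ep$. The tori with $s\in I_\ep$ fill approximately $\sqrt\delta\leq|z|\leq\sqrt2$. There the factor of $u_\ep$ is a smooth non-decreasing function $f_\ep(s)$. It has $f_\ep'>0$ exactly in the \textit{layer} $0<\Psi<w$.

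\section{A second variation}

\subsection{The linearized equation}
A complex function or field on $M$ is in \textit{mode} $j$ if its pull-back by $S_t$ is $e^{ij\sigma t}$ times itself. In the coordinates (2.4), a function in mode $j$ is $\sum_ma_me^{i(m\theta_1+j\theta_2)}$, and $u\cdot\nabla$ multiplies $a_m$ by $i(m+js)/\mu$. For $j\geq1$, let $\mathcal{H}_j$ be the space of divergence-free fields in $L^2(M)$ in mode $j$.

Let $u$ be a helical Beltrami field with a Lipschitz factor $f=f(s)$ such that $js\notin\mathbb{Z}$ on the support of $f'$. For $b\in\mathcal{H}_j$, we set
\begin{equation*}
\cM b=fb+gu,\qquad u\cdot\nabla g+b\cdot\nabla f=0, \tag{3.1}
\end{equation*}
where $g$ is in mode $j$ and vanishes where $f'=0$. The field $\cM b$ is divergence-free. We call $u$ \textit{$j$-non-degenerate} if the space of solutions of
\begin{equation*}
\nabla\times b=\cM b,\qquad b\in\mathcal{H}_j, \tag{3.2}
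\end{equation*}
is trivial for $j\geq2$, or has dimension at most one for $j=1$. The exception accounts for horizontal translations.

In the rest of this section, $j$ is fixed, $u=u_\ep$ and $\ep\to0$. Then $-1/2<js<0$ on the closed layer. Integrals over $M$ are divided by $p\ell$, so that the integral of a helical function over the tube is its integral over one disk. We set
\[
Q(b,b')=\int b\cdot\overline{b'}-\int\cM b\cdot\overline{A'},\qquad Q(b)=Q(b,b),
\]
where $A'$ is a vector potential of $b'$ in mode $j$ on the tube. A curl-free field $A$ in mode $j$ equals $\nabla(A\cdot Z)/(ij\sigma)$. Hence $Q$ does not depend on the potential. Since $u\cdot\nabla$ is invertible on the layer, we may take the potentials $A,A'$ of $b,b'$ orthogonal to $u$ there. Then $\nabla f\cdot(A\times\overline{A'})=0$, and integration by parts shows that $Q$ is Hermitian. The global potential $A'=b'\times Z/(ij\sigma)$ shows that every solution of (3.2) satisfies $Q(b,b')=0$ for all $b'\in\mathcal{H}_j$.

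We use the volume preserving coordinates $x=S_t(y,0)$. We write $b^1,b^2,b^3$ for the contravariant components of $b$, and $A_1,A_2,A_3$ for the covariant components of $A$, at $t=0$. Thus $A_3=A\cdot Z$. Let $a=A\cdot u$. Since
\[
b\cdot\nabla\Psi=\nabla\cdot\big(A\times(Z\times u)\big)=ij\sigma a-u\cdot\nabla A_3,
\]
we have $g=\Gamma''(\Psi)\big(A_3-ij\sigma(u\cdot\nabla)^{-1}a\big)$. Using $\mathrm{d}y=\mu\dd l\dd\theta_1$, we obtain
\begin{equation*}
\int\cM b\cdot\overline A=\int fb\cdot\overline A+\int\Gamma''A_3\overline a-\sum_m\int_0^w\frac{2\pi j\sigma\lambda\mu^2}{m+js}|a_m|^2\Theta''\dd l. \tag{3.3}
\end{equation*}

By Theorem 2.3 (i), $\ep u$ is bounded in $C^1$ as a function of $z$, and $(l,\theta_1)$ are uniformly $C^1$ coordinates near $|z|=1$. By (2.4), $\theta_2=O(\sigma\ep)$ in $C^1$ on $t=0$. Suppose that $A$ is bounded in $H^1(|z|<2)$. Then $\ep a$ is bounded in $L^2(\mathrm{d}\theta_1)$ on each level curve, and $\ep a_0$ is bounded in $H^1(\mathrm{d}l)$. The first two terms of (3.3) are bounded, and the terms with $m\neq0$ add up to $O(\sigma\ep)$. By (2.10), the term with $m=0$ contributes
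\begin{equation*}
+\frac{2\pi c_0+o(1)}{(p-1)\sigma\ep}\int_0^w|\ep a_0(l)|^2\Theta''\dd l,\qquad\text{where }\ \ep a_0(l)=\ep a_0(0)+O(\sqrt w). \tag{3.4}
\end{equation*}

\subsection{Counting of directions}

%prop3.1
\begin{prop}
For small $\ep$, $Q$ is positive definite on a subspace of $\mathcal{H}_j$ of codimension at most three.
\end{prop}

\begin{proof}
We fix a potential on $|z|<2$ by $(A_1,A_2)=\nabla^\perp(-\Delta)^{-1}b^3$, with the Dirichlet Laplacian, and
\[
\nabla^\perp A_3=(b^1+ij\sigma A_2,\ b^2-ij\sigma A_1),\qquad\int_\D A_3\dd z=0.
\]
This is solvable since $\nabla\cdot b=0$, and $\|A\|_{H^1(|z|<2)}\leq C\|b\|_2$. We impose the three conditions
\[
a_0(0)=0,\qquad\int_\D z_1A_3\dd z=\int_\D z_2A_3\dd z=0.
\]
Suppose that they hold with $\|b\|_2=1$ and $Q(b)\leq0$ along a sequence $\ep\to0$. As functions of $z$, a subsequence of $\ep b$ converges weakly in $L^2_{\rm loc}(\R^2)$ to some $(\nabla^\perp\phi,B)$ with $\int_{\R^2}|\nabla\phi|^2+|B|^2\leq1$. The potentials converge weakly in $H^1$ to $(A_*,\phi)$, where $A_*$ is a planar field with curl $B$.

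The term (3.4) is $O(w/(\sigma\ep))=O(\sigma)$. By compactness of embeddings and traces, the first two terms of (3.3) converge to
\[
c_0\int_\D(\nabla^\perp\phi\cdot\overline{A_*}+B\overline\phi)+c_0\oint_{\partial\D}\phi\,\overline{A_*}\cdot\mathrm{d}z=2c_0\,\mathrm{Re}\int_\D B\overline\phi.
\]
Hence
\[
\int_{\R^2}|\nabla\phi|^2+|B|^2\leq1\leq2c_0\,\mathrm{Re}\int_\D B\overline\phi\leq\int_\D|B|^2+c_0^2\int_\D|\phi|^2.
\]
Proposition 2.1 gives $\phi=0$, which contradicts the middle inequality.
\end{proof}

%prop3.2
\begin{prop}
For small $\ep$, $Q$ is negative definite on a subspace of $\mathcal{H}_j$ of dimension three if $j\geq2$, and of dimension two if $j=1$.
\end{prop}

\begin{proof}
We first use real fields in the modes $\pm j$, for which $Q(b+\overline b)=2Q(b)$. Let $\xi$ be such a field, smooth with compact support, and set $v=\nabla\times(\xi\times u)$, as in the energy principle \cite{BFKK}. Then $\cM v=\nabla\times(\xi\times\omega)$ and
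\[
v-\xi\times\omega=\Sigma u-\nabla(\xi\cdot u),\qquad\Sigma=\nabla\xi+{}^t\nabla\xi-(\nabla\cdot\xi)\mathrm{Id}.
\]
Therefore
\begin{equation*}
Q(v,b')=\int(v-\xi\times\omega)\cdot\overline{b'}=\int\Sigma u\cdot\overline{b'}. \tag{3.5}
\end{equation*}
Transport $u$ as a flux by $x\mapsto x+\tau\xi$. Since $\omega\times u=0$, the second derivative of its energy at $\tau=0$ is $\int|v|^2-v\cdot(\xi\times\omega)=Q(v)$. In Lagrangian variables, the energy density is $\frac12|u+\tau(\nabla\xi)u|^2/\det(1+\tau\nabla\xi)$. Thus $Q(v)=\int\mathcal{W}$ with
\[
\mathcal{W}=|(\nabla\xi)u|^2-2(\nabla\cdot\xi)\,u\cdot(\nabla\xi)u+\tfrac12|u|^2\big((\nabla\cdot\xi)^2+\mathrm{tr}(\nabla\xi)^2\big).
\]
If $\phi$ vanishes near the tube and $v_1=(\nabla^\perp\phi,0)$, then
\begin{equation*}
Q(v+v_1)=\int\mathcal{W}+2v_1\cdot\Sigma u+|v_1|^2. \tag{3.6}
\end{equation*}

For $\alpha,\beta\in\mathbb{C}$, with $\beta=0$ if $j=1$, define the plane curves
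\[
Y(t)=de^{-i\sigma t},\qquad X(t)=\alpha e^{-i(1+j)\sigma t}+\beta e^{-i(1-j)\sigma t}.
\]
Let $Y_m$, $X_m$ be their values at $t=x_3+m\ell$. With a cut-off $\chi$ equal to $1$ on $[0,r_0]$ and to $0$ on $[2r_0,\infty)$, we take
\[
\xi=\sum_{m=0}^{p-1}\chi(|y-Y_m|)\big(X_m,\,-X_m'\cdot(y-Y_m)\big).
\]
In $|y-Y_m|<r_0$, $\nabla\xi$ is antisymmetric up to $O(\sigma^2)$, and
\[
\mathcal{W}=-\big(X_m'\wedge(u_1,u_2)\big)^2+O(\sigma^3|u|^2).
\]
By (2.6) and (2.8), the integral of $\mathcal{W}$ over these regions tends to
\begin{equation*}
-\pi(p-1)\big((j+1)^2|\alpha|^2+(j-1)^2|\beta|^2\big). \tag{3.7}
\end{equation*}

The rest of (3.6) converges, on each plane $\sigma x_3=\mathrm{const}$, to the same expression for the planar flow $\nabla^\perp\psi_0$, where $\psi_\tau=-\sum_m\log|y-Y_m-\tau X_m|$ and $d=1$. To evaluate it, replace the point vortices by radial ones supported where $\xi$ is constant. The functional $\frac12\int|\nabla\psi_\tau|^2+\int\psi_\tau\Delta\psi_\tau$ equals
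\[
\pi\sum_{m\neq m'}\log|Y_m-Y_{m'}+\tau(X_m-X_{m'})|
\]
up to a divergent term independent of $\tau$. We change variables by $y+\tau\xi$ and differentiate twice. The second order variation of the stream function drops out by the Poisson equation. For $\phi=\partial_\tau[\psi_\tau(y+\tau\xi)]_{\tau=0}$, we obtain
\[
\int_{\R^2}\mathcal{W}+2\nabla^\perp\phi\cdot\Sigma\nabla^\perp\psi_0+|\nabla\phi|^2=-\pi\sum_{m\neq m'}\mathrm{Re}\frac{(X_m-X_{m'})^2}{(Y_m-Y_{m'})^2}.
\]
This $\phi$ is smooth, with $\nabla\phi\in L^2$. We multiply it by fixed logarithmic cut-offs vanishing near the points $Y_m$. This changes the left-hand side by an arbitrarily small amount, and makes $\phi$ admissible in (3.6).

We average in $x_3$ and add (3.7). Up to that small error, the limit of (3.6) is
\[
-\pi\sum_{m=1}^{p-1}\Big((j+1)^2|\alpha|^2+(j-1)^2|\beta|^2+2\,\mathrm{Re}(q_m\alpha\beta)\Big),\quad q_m=\frac{(1-\kappa^{(1+j)m})(1-\kappa^{(1-j)m})}{(1-\kappa^m)^2}.
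\]
For $j\geq2$ we have $|q_m|<j^2-1$, since $|1-\kappa^{km}|\leq|k||1-\kappa^m|$ with strict inequality for $|k|\geq2$. So the limit is negative definite for every $j\geq1$. The construction is real linear in $(\alpha,\beta)$ and commutes with $S_t$. It thus gives a complex subspace of $\mathcal{H}_j$, of dimension two for $j\geq2$ and one for $j=1$, on which $Q\leq-c(|\alpha|^2+|\beta|^2)$.

For the last direction, take $b_0=\nabla\times A$ in mode $j$, where $A_3=0$ and $(A_1,A_2)$ is a fixed field in $C_c^\infty(|z|<2)$ equal to $iz$ near $|z|=1$. Then $\|b_0\|_2=O(1)$ and $\ep a_0(0)\to1$. By (3.4), $Q(b_0)\to-\infty$. By (3.5), $Q(v+v_1,b_0)=O(|\alpha|+|\beta|)$, since $u$ is bounded in $L^2$ of the tube. Hence $Q$ is negative definite on the span.
\end{proof}

%lem3.3
\begin{lem}
For each $j\geq1$, $u_\ep$ is $j$-non-degenerate for all sufficiently small $\ep$, depending on $j$.
\end{lem}

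\begin{proof}
The form $Q$ is non-positive on the direct sum of the solution space of (3.2) and the subspace of Proposition 3.2. By Proposition 3.1, this sum has dimension at most three.
\end{proof}

\section{Bending of helical tubes}

\subsection{The Biot-Savart law}
We now fix $\ep$. Let $I\subset[-1,1]$ be a compact interval slightly larger than $I_\ep$ at both ends. Let $N=\overline\D\times\T$, with points $(\rho e^{i\theta_1},\theta_2)$. We identify the \textit{collar} $\{\rho\geq1/2\}$ with $I\times\T^2$ by a decreasing affine function $s(\rho)$.

The map (2.4) of $u_\ep$ has the form $S_{\theta_2/\sigma+t}(y,0)$, where $y$ and $t$ are functions of $(s,\theta_1)$. Extending $y$ and $t$ symmetrically over the disk, we obtain a smooth embedding $\Phi_*:N\to M$ satisfying the last two identities of (2.5). We consider $\Phi=\Phi_*+\phi$, where $\phi$ is given on the collar with a small Lipschitz norm. It is extended inside as $\phi|_{\rho=1/2}$ times a fixed cut-off in $\rho$ vanishing for $\rho\leq1/3$. Then $\Phi$ is a bi-Lipschitz embedding.

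Our fields are smooth along the tori only, cf. the striated regularity of \cite{Chemin}. Let $Y^k$ be the space of functions on $N$ with $\partial_\theta^\alpha V\in L^\infty$ for $|\alpha|\leq k$. Let $X^k$ be the space of $V\in Y^{k+1}$ such that $\partial_\rho\partial_\theta^\alpha V$ is bounded on $\{\rho>1/4\}$ for $|\alpha|\leq k$. For closed $K\subset I$, the space $X^k(K\times\T^2)$ consists of functions whose $\theta$-derivatives up to order $k$ are Lipschitz. We extend them to the collar by linear interpolation in $s$, and constantly beyond the ends of $K$.

Convolution in $\theta$ gives the usual smoothing operators and interpolation inequalities on these scales. A map is \textit{tame} if its $k$-th norm is bounded by $C_k(1+\|\cdot\|_{k+r})$, with $r$ independent of $k$, when a fixed low norm of the argument is bounded. Products and compositions of tame maps are tame.

For large $n$, set $R=n\ell/(2\pi)$ and
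\[
\Xi_n(x)=\big(\varrho\cos(x_3/R)-R,\ x_2,\ \varrho\sin(x_3/R)\big),\qquad\varrho=(R^2+2Rx_1)^{1/2}.
\]
This map embeds the $n$-fold cover of a bounded part of $M$ into $\R^3$. It preserves the volume and the field $e_2$, commutes with $\iota$, and converts the period translation into a rotation by $2\pi/n$. For $\omega$ on $M$, we push its lift forward by $\Xi_n$, apply the Biot-Savart law of $\R^3$, and pull the result back. This defines a divergence-free field $\mathbf{B}_n\omega$ on a bounded part of $M$. We set $\mathbf{B}_\infty=\mathbf{B}$ and
\[
\cB H=v\circ\Phi,\qquad v=\mathbf{B}_n[H\circ\Phi^{-1}],
\]
where $H\circ\Phi^{-1}$ is extended by zero.

%prop4.1
\begin{prop}
The following holds uniformly for large $n\leq\infty$, and the maps converge in the stated norms as $n\to\infty$.

\noindent
(i) $\cB$ and its commutators of order $k$ with $\partial_\theta$ are bounded from $L^2$ to $H^{7/8}$ and from $L^4$ to $L^\infty$, with norms at most $C_k(1+\|\phi\|_{X^k})$. The operator $\cB$ is norm continuous in $\phi\in X^0$.

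\noindent
(ii) $(\phi,H)\mapsto\cB H$ is a tame $C^2$ map from $X^k\times Y^k$ to $Y^k$ and from $X^{k+1}\times Y^{k+1}$ to $X^k$. It is analytic for $n=\infty$.

\noindent
(iii) On $\{\rho>1/4\}$, $(\phi,H)\mapsto(\nabla v)\circ\Phi$ is continuous and tame from $X^{k+2}\times X^{k+2}$ to $X^k$.
\end{prop}

\begin{proof}
The kernel of $\mathbf{B}_n$ is a sum over the periods $|m|\leq n/2$. The $m$-th term is $O(m^{-2})$ with all derivatives, uniformly in $n$, and $\Xi_n\to\mathrm{id}$ in $C^\infty_{\rm loc}$. So the kernel is locally of the form $\mathsf{k}_n(x,x-x')$ with
\[
|\partial_x^\alpha\partial_z^\beta\mathsf{k}_n(x,z)|\leq C_{\alpha\beta}|z|^{-2-|\beta|},
\]
and $\mathsf{k}_n-\mathsf{k}_\infty$ obeys these bounds with constants tending to zero. The kernel of $\cB$ at $a,a'\in N$ is
\[
\mathsf{k}_n\big(\Phi(a),\Phi(a)-\Phi(a')\big)\,|\det\nabla\Phi(a')|.
\]
It is $O(|a-a'|^{-2})$, and its gradient in $a$ is $O(|a-a'|^{-3})$.

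A commutator with $\partial_\theta$ applies $\partial_\theta+\partial_{\theta'}$ to the kernel. Each $z$-derivative of $\mathsf{k}_n$ then comes with a difference $\partial_\theta^\alpha\Phi(a)-\partial_\theta^\alpha\Phi(a')=O(|a-a'|)$. So both bounds persist, with tame constants by interpolation. The same applies to variations of $\phi$. The first bound gives $L^4\to L^\infty$. By Schur's test, both bounds give the $L^2$ modulus of continuity $C|h|\log(1/|h|)\|H\|_2$, and hence $L^2\to H^{7/8}$. This proves (i) and the first part of (ii). The kernel $\mathsf{k}_\infty$ extends holomorphically to a cone $|\mathrm{Im}\,z|<c|\mathrm{Re}\,z|$, which gives the analyticity.

For the transversal derivative, recall that the Biot-Savart field in $\R^3$ solves
\[
\nabla\times v+\nabla\varpi=\omega,\qquad\nabla\cdot v=0,
\]
where $\varpi$ is given by a kernel of the same class. This is a determined first order elliptic system for $(v,\varpi)\in W^{1,4}_{\rm loc}$, and so is its pull-back by $\Xi_n$. It can be solved for the derivative normal to the tori. Thus, on $\{\rho>1/4\}$, $\nabla(v,\varpi)\circ\Phi$ is a linear combination of $H$, $(v,\varpi)\circ\Phi$ and $\partial_\theta[(v,\varpi)\circ\Phi]$, with coefficients analytic in $\Phi$ and $\partial_\theta\Phi$. Multiplying by $\partial_\rho\Phi$ gives the second part of (ii). The same formula then gives (iii).
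\end{proof}

Let $|H|_k=\sum_{|\alpha|\leq k}\|\partial_\theta^\alpha H\|_2$.

%prop4.2
\begin{prop}
Let $\cK$ be an operator on $L^2(N)$ within distance $1/4$ of a fixed compact operator. Suppose that its commutators with $\partial_\theta$ of order $i\leq k$ have norms at most $\Lambda_i$. If $H=\cK H+H_0$ in $L^2$, then
\[
|H|_k\leq C_k\Big(|H_0|_k+|H|_0+\sum_{i=1}^k\Lambda_i|H|_{k-i}\Big).
\]
\end{prop}

\begin{proof}
There is a projection $\Pi$ onto finitely many Fourier modes in $\theta$ with $\|\cK(1-\Pi)\|\leq1/2$. Hence $\|H\|_2\leq2\|(1-\cK)H\|_2+C\|\Pi H\|_2$ for all $H$. We apply this successively to difference quotients of $\partial_\theta^\alpha H$.
\end{proof}

\subsection{An equation for invariant tori}
A \textit{profile} is a function $f\in C(I)$ vanishing at $\min I$. We regard it as a function on $N$, constant inside the collar. We set
\[
K_\gamma=\{s\in[-1,1]\ |\ |k_1+sk_2|\geq\gamma|k|^{-3/2}\text{ for all }k\in\mathbb{Z}^2\setminus\{0\}\}.
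\]
Its complement in $[-1,1]$ has measure $O(\gamma)$. Let $K=K_\gamma\cap I$. Let $f_0$ be a Lipschitz profile with $f_0'=0$ a.e. outside $K$, and let $P$ be a finite-dimensional space of such profiles.

The unknown is $\x=(\phi,U,\mu,W,h)$, where $\phi,U\in X^k$, $\mu(s)>0$ is Lipschitz, $W\in\R$ and $h\in P$. We write $\|\x\|_k$ for the sum of the norms. We impose $\Phi(-\theta)=\iota\Phi(\theta)$ and $U(-\theta)=-\iota U(\theta)$, and call fields with the parity of $U$ symmetric. With $f=f_0+h$, we set
\begin{equation*}
\begin{gathered}
u=\mathbf{B}_n[(fU)\circ\Phi^{-1}]+We_2,\\
\cF_1(\x)=U-u\circ\Phi\quad\text{on }N,\qquad\cF_2(\x)=D\Phi-\mu\,u\circ\Phi\quad\text{on }K\times\T^2.
\end{gathered}\tag{4.1}
\end{equation*}
By Proposition 4.1, $\cF=(\cF_1,\cF_2)$ is a tame $C^2$ map with symmetric values.

If $\cF=0$, then $u$ is tangent to the tori with $s\in K$. Thus $u\cdot\nabla(f\circ\Phi^{-1})=0$ a.e., and $(f\circ\Phi^{-1})u$ is divergence-free. It is therefore the curl of its Biot-Savart field. Hence a zero of $\cF$ gives a Beltrami field in $\R^3$ for $n<\infty$, and on $M$ for $n=\infty$. By elliptic regularity, this field is $C^{1,\alpha}$ for $\alpha<1$.

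A \textit{helical solution} is a zero of (4.1) with $n=\infty$ and $W=0$, which is equivariant under $S_t$ and satisfies $\cF_2=0$ on the whole collar.

%prop4.3
\begin{prop}
A helical solution with $\phi\in X^1$, $U\in X^0$ and a Lipschitz profile satisfies $\phi,U\in X^k$ for all $k$.
\end{prop}

\begin{proof}
Suppose that $\phi\in X^k$ and $U\in Y^k$, which holds for $k=1$. The vorticity is Lipschitz, and $H=(\partial_{x_i}\omega)\circ\Phi$ satisfies $\cB H=(\partial_{x_i}u)\circ\Phi$ and
\[
H=f\cB H+H_0,\qquad H_0=\big(\nabla f\,(\nabla\Phi)^{-1}e_i\big)U\in Y^k.
\]
By Proposition 4.2, $|H|_k<\infty$. By Proposition 4.1 (i) and $H^{7/8}\subset L^4$, these derivatives of $H$ are in $L^4$, and then in $L^\infty$. Hence $(\nabla u)\circ\Phi\in Y^k$ and $U\in X^k\subset Y^{k+1}$. By (2.5), $\phi\in X^{k+1}$.
\end{proof}

We linearize (4.1) in the frame of the parameterization method \cite{LGJV}. Let
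\[
L=(\nabla u)\circ\Phi,\quad\tau_a=\partial_{\theta_a}\Phi,\quad\nu=\frac{\tau_1\times\tau_2}{|\tau_1\times\tau_2|^2},\quad\cJ=(\tau_1\times\tau_2)\cdot\partial_s\Phi.
\]
We decompose a vector as $G=G^0\nu+G^1\tau_1+G^2\tau_2$, and write $G^\top=(G^1,G^2)$. The mean over $\T^2$ is $\langle\cdot\rangle$, and $\Omega=(1,s)$. Set $T=(D-\mu L)\nu$. On $K\times\T^2$ we have $(D-\mu L)\tau_a=\partial_{\theta_a}\cF_2$. Since $\det(\tau_1,\tau_2,\nu)=1$ and $\mathrm{tr}\,L=0$,
\[
T^0=-\det(\partial_{\theta_1}\cF_2,\tau_2,\nu)-\det(\tau_1,\partial_{\theta_2}\cF_2,\nu).
\]

Variations are denoted by dots. Write $\dot\Phi=\xi\nu+\eta^1\tau_1+\eta^2\tau_2$ and $V=\dot u\circ\Phi$. Then
\begin{equation*}
\begin{aligned}
V&=\cB\big[\dot hU+f(\dot U-L\dot\Phi)-f'\cJ^{-1}\xi U-f(\nabla\cF_1)(\nabla\Phi)^{-1}\dot\Phi\big]+\dot We_2,\\
\dot\cF_1&=\dot U-L\dot\Phi-V,\\
\dot\cF_2&=(D\xi)\nu+\sum_a\Big(D\eta^a+T^a\xi-\frac{\dot\mu}\mu\Omega^a\Big)\tau_a-\mu V+\Big[\xi T^0\nu+\eta\cdot\partial_\theta\cF_2+\frac{\dot\mu}\mu\cF_2\Big].
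\end{aligned}\tag{4.2}
\end{equation*}

At a helical solution, we differentiate $D\Phi=\mu u\circ\Phi$ in $s$. The normal component gives $D\cJ=0$, so that $\cJ=\cJ(s)$. The mean of the tangential components gives $\cJ\,\Omega\wedge\langle T^\top\rangle=-1$. Hence $\Omega\wedge\langle T^\top\rangle$ is bounded away from zero near a helical solution, for large $n$. We may therefore define
\[
\xi[G]=D^{-1}G^0+\frac{\Omega\wedge\langle G^\top-T^\top D^{-1}G^0\rangle}{\Omega\wedge\langle T^\top\rangle},
\]
where $D^{-1}$ acts on the non-zero Fourier modes and annihilates the mean. For symmetric $G$, the component $G^0$ is odd in $\theta$, and $G^\top$, $T^\top$ are even. Then the system
\begin{equation*}
D\xi=G^0,\qquad D\eta+T^\top\xi-\mu^{-1}\dot\mu\,\Omega=G^\top\qquad\text{on }K\times\T^2 \tag{4.3}
\end{equation*}
has the solution $\xi=\xi[G]$, $\eta=D^{-1}(G^\top-T^\top\xi)$, $\dot\mu=\mu\langle T^1\xi-G^1\rangle$, with the required parity. This solution is tame, since $(k\cdot\Omega)^{-1}$ has Lipschitz norm $O(|k|^4)$ on $K$. We set
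\begin{equation*}
\cM V=fV-f'\cJ^{-1}\xi[\mu V]\,U,\qquad\cK=\cM\cB. \tag{4.4}
\end{equation*}
At a helical solution, these operators preserve the modes, and $\cM$ agrees with (3.1) in every mode $j\neq0$.

%prop4.4
\begin{prop}[Averaging]
$\|D^{-1}G\|_{L^2(K\times\T^2)}\leq C_\gamma\|G\|_{H^{3/4}(I\times\T^2)}$.
\end{prop}

\begin{proof}
If $|k_1|\geq2|k_2|$, then $|k\cdot\Omega|\geq1/2$. Otherwise $|k|\leq3|k_2|$, and
\[
\int_K\frac{\mathrm{d}s}{|k_1+sk_2|^2}\leq\frac2{|k_2|}\int_{\gamma|k|^{-3/2}}^\infty\frac{\mathrm{d}t}{t^2}\leq\frac6\gamma|k|^{1/2}.
\]
Extend $G$ to $\R\times\T^2$. By the Cauchy-Schwarz inequality, its Fourier coefficients satisfy
\[
\sup_s|G_k(s)|^2\leq C|k|^{-1/2}\int_\R(|k|+|t|)^{3/2}|\widehat{G_k}(t)|^2\dd t.
\]
We multiply the two estimates and sum over $k\neq0$.
\end{proof}

Lipschitz functions are multipliers on $H^{3/4}$. Thus $\cM$ and its commutators with $\partial_\theta$ are bounded from $H^{3/4}$ to $L^2$, with tame norms. By Proposition 4.1, $\cK$ is \textit{compact} on $L^2(N)$, its commutators have tame norms, and it is norm continuous in $\x$ and as $n\to\infty$.

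\subsection{Persistence}
We consider, on symmetric fields $H\in L^2(N)$,
\begin{equation*}
\cT(H,\dot W,\dot h)=H-\cM(\cB H+\dot We_2)-\dot hU,\qquad\dot W\in\R,\quad\dot h\in P. \tag{4.5}
\end{equation*}

%lem4.5
\begin{lem}
Let $\x_0$ be a helical solution with the profile $f_0$. Suppose that $\cT$ at $\x_0$ maps onto the symmetric fields in $L^2(N)$. Then for all large $n$, $\cF$ has a zero belonging to every $X^k$. These zeros converge to $\x_0$ in $\|\cdot\|_1$ as $n\to\infty$.
\end{lem}

\begin{proof}
For $\x$ near $\x_0$ and large $n$, $\cT$ has a uniformly bounded right inverse. Given symmetric $g=(g_1,g_2)$, we use it to solve
\begin{equation*}
\cT(H,\dot W,\dot h)=fg_1-f'\cJ^{-1}\xi[g_2]\,U. \tag{4.6}
\end{equation*}
Proposition 4.2, induction and interpolation give tame bounds for $|H|_k$. Hence all $\theta$-derivatives of $V=\cB H+\dot We_2$ have tame bounds in $H^{7/8}$. They are then bounded in $L^4(N)$, and in $L^\infty$ on the collar because $H^{7/8}(I)\subset L^\infty(I)$. By (4.6) the same holds for $H$. Proposition 4.1 now gives tame bounds for $V$ in $Y^k$, then for $H$ in $Y^k$, and finally for $V$ in $X^k$.

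We solve (4.3) with $G=\mu V+g_2$, extend $\dot\Phi$ and $\dot\mu$ from $K$, and set $\dot U=L\dot\Phi+V+g_1$. This defines $\dot\x=\cR g$. By (4.4)--(4.6), the first three terms in the first bracket of (4.2) add up to $H$. So $\cF'\cR g-g$ consists of the terms of (4.2) containing $\cF$. Thus there is $r\geq1$ such that, uniformly for large $n$ and small $\|\x-\x_0\|_{2r}$,
\[
\begin{gathered}
\|\cF\|_k\leq C_k(1+\|\x\|_{k+r}),\qquad\|\cF'v\|_0\leq C\|v\|_r,\qquad\|\cF''(v,v)\|_0\leq C\|v\|_r^2,\\
\|\cR g\|_k\leq C_k(\|g\|_{k+r}+\|\x\|_{k+r}\|g\|_r),\qquad\|\cF'\cR g-g\|_0\leq C\|\cF\|_r\|\cR g\|_r.
\end{gathered}
\]
Moreover $\|\cF(\x_0)\|_0\to0$ as $n\to\infty$.

We conclude by the Nash-Moser iteration, cf. \cite{Ze}. With even smoothing operators $\Pi_t$ in $\theta$, set
\[
v_i=\cR(\x_i)\cF(\x_i),\qquad\x_{i+1}=\x_i-\Pi_{t_i}v_i,\qquad t_{i+1}=t_i^{3/2}.
\]
The numbers $\beta_i=1+\|\x_i\|_{k+2r}$ satisfy $\|v_i\|_k\leq C_k\beta_i$ and $\beta_{i+1}\leq C_kt_i^{2r}\beta_i$. Hence $\beta_i\leq C_k't_i^{5r}$ for every $k$, with $C_k'$ independent of $t_0\geq2$.

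Suppose that $\|\cF(\x_i)\|_0\leq t_i^{-8r}$. Interpolation with $k=20r$ gives $\|v_i\|_r\leq C\|\cF(\x_i)\|_{2r}\leq Ct_i^{-6.7r}$. Therefore, for large $t_0$,
\[
\|\cF(\x_{i+1})\|_0\leq C\big(t_i^{-13.4r}+t_i^{-19r}\|v_i\|_{20r}\big)\leq t_i^{-12r}=t_{i+1}^{-8r},
\]
and $\|\x_{i+1}-\x_i\|_{2r}\leq Ct_i^{-5r}$. For each large $t_0$, the induction starts once $n$ is large, and it stays within $Ct_0^{-5r}$ of $\x_0$. By interpolation, $\x_i$ converges in every norm to a zero of $\cF$.
\end{proof}

\section{Non-degenerate profiles}

\subsection{An analytic family of helical solutions}
It remains to find a helical solution to which Lemma 4.5 applies. We fix a small $\ep_*$, construct $\Phi_*$ from $u_{\ep_*}$, and denote the corresponding helical solution by $\x_*$ and its profile by $f_*$. In mode $0$, $D$ acts on functions as $\partial_{\theta_1}$. So in this mode (4.2)--(4.6) make sense with $K=I$, for any Lipschitz profile.

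%prop5.1
\begin{prop}
There are $\gamma_0>0$, a compact interval $I_0$ on which $f_*'>0$, and a finite-dimensional space $P$ of Lipschitz profiles with derivatives supported in $I_0\cap K_{\gamma_0}$, such that $\cT(\cdot,0,\cdot)$ at $\x_*$ is surjective in mode $0$.
\end{prop}

\begin{proof}
We identify $N$ with its image. Let $H_0$ be smooth, helical, symmetric and supported in the interior. Let $\phi_0,\Gamma_0$ be the potentials of $b_0=\mathbf{B}H_0$, and set $\zeta_0=f_*\Gamma_0/|Z|^2$. By Theorem 2.3 (iii), there are $\phi,c,\dot\lambda$ such that
\[
\phi-\phi_0=c+\int G(\dot\zeta+\zeta_0),\qquad\int(\dot\zeta+\zeta_0)=0,
\]
where $\dot\zeta$ is the variation of $\zeta$ along $(\phi,\dot\lambda)$. Let $b_1$ be the field with the potentials $\phi-\phi_0$ and $\Gamma'\phi+\dot\lambda\Theta$, and set $b=b_0+b_1$. The field $b_1$ decays, and (2.2) gives
\[
\nabla\times b_1=f_*b+(\Gamma''\phi+\dot\lambda\Theta')u.
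\]
Since $u\cdot\nabla\phi+b\cdot\nabla\Psi=0$, the function $(\mathrm{d}s/\mathrm{d}l)\phi+\cJ^{-1}\xi[\mu b]$ is a smooth function $k(s)$ of $s$ alone. Hence $\nabla\times b_1=\cM b+\dot hu$ with $\dot h=f_*'k+\dot\lambda f_*/\lambda$. For $H=H_0+\nabla\times b_1$, we have $\mathbf{B}H=b$ and $\cT(H,0,\dot h)=H_0$.

Thus the range is dense if we allow all profiles $\dot h$ with derivative supported in the layer. The range of $1-\cK$ is closed with finite codimension, so finitely many $\dot h$ suffice for surjectivity. We replace each $\dot h'$ by $\dot h'1_{I_0\cap K_{\gamma_0}}$. If $I_0$ nearly fills the layer and $\gamma_0$ is small, then $\dot h$ changes little in $C(I)$, and surjectivity persists.
\end{proof}

%prop5.2
\begin{prop}
There are a Banach space $E$, a ball $\mathcal{O}$ of pairs $\z=(e,f)$ centered at $(0,f_*)$, where $e\in E$ and $f$ is a profile with the supremum norm, and an analytic map
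\[
\mathcal{O}\ni\z\longmapsto(\phi,U,\mu,h)\in X^1\times X^0\times\mathrm{Lip}(I)\times P
\]
whose values are helical solutions with the profile $f+h$. Every helical solution close to $\x_*$, with a profile $f$ close to $f_*$, is obtained from some $(e,f)\in\mathcal{O}$ with $h=0$.
\end{prop}

\begin{proof}
We consider (4.1) in mode $0$ with $n=\infty$, $W=0$, $K=I$, and with $f_0=f$ as a parameter. By Proposition 4.1 (ii), it is analytic into $X^0\times X^0$. By the implicit function theorem, it suffices to show that $\cR$ is a bounded right inverse at $\x_*$ between these spaces. Then $E$ is the kernel of $\cF'(\x_*)$.

In mode $0$, $D^{-1}$ is an integration in $\theta_1$, and all coefficients are smooth. So $\cM$ is bounded on $L^6$, $C^{1/2}$ and $X^0$. For $g\in X^0$, (4.6) reads $H=\cM V+H_0$ with $V=\cB H$ and $H_0\in X^0$. Elliptic regularity gives $V\in H^1$, $H\in L^6$ and $V\in C^{1/2}$. Since $\cM V$ vanishes near $\partial N$, we have $\cB\cM V\in C^1$. Also $\cB H_0\in X^0$ by Proposition 4.1 (ii). Hence $V\in X^0$, and (4.3) gives $\dot\Phi\in X^1$, $\dot\mu\in\mathrm{Lip}(I)$ and $\dot U\in X^0$, with bounds.
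\end{proof}

We record four properties of this family, for solutions with Lipschitz profiles whose derivatives are supported in a fixed compact subset of the interior of $I$.

\smallskip
\noindent
(a) For $\ep$ near $\ep_*$, we dilate $u_\ep$ so that its pitch agrees with that of $u_{\ep_*}$. This does not change rotation numbers. By (2.4) and (2.5), $u_\ep$ and all helical solutions $C^1$-close to it belong to the family. Conversely, convergence in $\mathcal{O}$ to the point of $u_\ep$ implies $C^1$-convergence of the fields. Indeed, $(\nabla u)\circ\Phi=\nabla U(\nabla\Phi)^{-1}$ on the collar, and elsewhere the factor is locally constant and interior estimates apply.

\smallskip
\noindent
(b) For $j\geq1$, the map $H\mapsto b=\mathbf{B}[H\circ\Phi^{-1}]$ identifies the kernel of $1-\cK$ in mode $j$ with the solutions of (3.2). Here $b\in L^2$, because a compactly supported divergence-free field in mode $j$ has zero integral.

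\smallskip
\noindent
(c) Consider a simplex in $\mathcal{O}$ whose vertices have Lipschitz profiles with derivatives supported in one $K_\gamma$. On it, $\cK$ is norm continuous, and it is analytic in each mode $j\geq1$. For an analytic family of compact operators, a lower bound on $\dim\ker(1-\cK)$ is locally equivalent to the vanishing of finitely many analytic minors. So if one point of the simplex is $j$-non-degenerate, then the $j$-non-degenerate points are open and dense in it.

\smallskip
\noindent
(d) If $\z\to(0,f_*)$ and $f'\to f_*'$ in $L^4(I)$, then $\cK$ converges in norm in mode $0$. The same holds in mode $j$ if $js$ stays away from $\mathbb{Z}$ on the supports of $f'$. Indeed, in these cases $V\mapsto\xi[\mu V]$ is bounded on $L^4$ over the supports, and $H^{7/8}\subset L^4$.

\subsection{Continuation in the thickness}
We call a profile \textit{$\ep$-admissible} if it is Lipschitz and non-decreasing, and its derivative is supported in $I_\ep\cap K_\gamma$ for some $\gamma>0$. We call $\ep$ \textit{$j$-good} if $u_\ep$ is a $C^1$-limit of $j$-non-degenerate helical solutions with $\ep$-admissible profiles. This notion does not depend on $\ep_*$. We fix $\ep_0$ so small that the results of Section 2 hold for $0<\ep\leq\ep_0$.

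%lem5.3
\begin{lem}
The number $\ep_0$ is $j$-good for every $j\geq1$.
\end{lem}

\begin{proof}
Fix $\ep_*\in(0,\ep_0]$. Let $\ep$ be so close to $\ep_*$ that $u_\ep$ is given by a point $(e,f_\ep)\in\mathcal{O}$ with $h=0$, and that $f_\ep'\geq c>0$ on $I_0\subset I_\ep$. Define the profile $f^\gamma$ by $(f^\gamma)'=f_\ep'1_{K_\gamma}$, and set $\z^\gamma=(e,f^\gamma)$. As $\gamma\to0$, we have $\z^\gamma\to(e,f_\ep)$ and $h(\z^\gamma)\to0$. Since $h'$ is supported in $I_0\cap K_{\gamma_0}$, the profile $f^\gamma+h(\z^\gamma)$ is $\ep$-admissible for small $\gamma$.

First take $\ep=\ep_*=\ep_1$, where $\ep_1<\ep_0$ is so small that Lemma 3.3 applies to $j$. By (b) and (d), $\z^\gamma$ is $j$-non-degenerate for small $\gamma$. By (a), $\ep_1$ is $j$-good.

Next let $\ep'\leq\ep$ both be close to an arbitrary $\ep_*$, and suppose that $\ep'$ is $j$-good. By (a), there is a $j$-non-degenerate $\z'\in\mathcal{O}$ with $h(\z')=0$ and an $\ep'$-admissible profile. This profile is $\ep$-admissible, because $I_{\ep'}\subset I_\ep$. By (c), $(1-t)\z^\gamma+t\z'$ is $j$-non-degenerate for some arbitrarily small $t>0$. For small $t$ and $\gamma$, its profile, including $h$, is $\ep$-admissible as above. Hence $\ep$ is $j$-good.

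By compactness of $[\ep_1,\ep_0]$, finitely many such steps lead from $\ep_1$ to $\ep_0$.
\end{proof}

%lem5.4
\begin{lem}
Let $\ep_*=\ep_0$. For every small $\gamma$, there is a helical solution satisfying the assumption of Lemma 4.5, with $P$ as in Proposition 5.1. Its profile $f_0$ is $\ep_0$-admissible, and $f_0'$ has a positive lower bound a.e. on $I_{\ep_0}\cap K_\gamma$. These solutions tend to $\x_*$ as $\gamma\to0$.
\end{lem}

\begin{proof}
Let $\z_0=(0,f)$ with $f'=(f_*'+\gamma)1_{I_{\ep_0}\cap K_\gamma}$. By Proposition 5.1 and (d), $\cT$ is surjective in mode $0$ at $\z_0$ for small $\gamma$. Since $\cK$ is compact, there is $j_0\geq1$ such that its norm is less than $1/2$ on the sum of the modes $|j|>j_0$.

For $1\leq j\leq j_0$, Lemma 5.3 gives a $j$-non-degenerate $\z_j\in\mathcal{O}$ with $h=0$ and an $\ep_0$-admissible profile. By (c), the simplex with vertices $\z_0,\dots,\z_{j_0}$ contains points arbitrarily close to $\z_0$ which are $j$-non-degenerate for all $j\leq j_0$. We take such a point so close that both properties of $\z_0$ persist. Its profile is as stated.

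At this point, $\cT$ is surjective in mode $0$, and $1-\cK$ is invertible on the sum of the modes $|j|\geq2$. The real kernel of $1-\cK$ in the modes $\pm1$ has dimension zero or two. In the latter case $S_t$ acts on it by rotations and $\iota$ by a reflection. So on symmetric fields in these modes, $1-\cK$ has a cokernel of dimension at most one. It remains to show that $\cM e_2$ is not in its range.

Suppose that $H=\cM(\cB H+e_2)$. Then $\dot\omega=H\circ\Phi^{-1}$ is divergence-free. With $b=\mathbf{B}\dot\omega$, it satisfies $\dot\omega=f_0(b+e_2)+gu$ for a scalar $g$. Hence
\[
-\omega\times e_2=\dot\omega\times u+\omega\times b=\nabla\cdot\big(u\otimes b+b\otimes u-(u\cdot b)\mathrm{Id}\big).
\]
The tensor is $O(r^{-2})$, so integration over $M$ gives $\int_M\omega_3=0$. This is impossible, since this integral is close to $2\pi p\ell$.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
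We apply Lemma 4.5 to the solution of Lemma 5.4, with a set $K=K_{\gamma'}\cap I$ containing the supports of $f_0'$ and of the derivatives of $P$. For all large $n$, we obtain a Beltrami field $u$ in $\R^3$ with a compactly supported Lipschitz factor and $u-We_2=O(|x|^{-2})$. By Proposition 4.1 (iii), $\nabla u$ is Lipschitz on the image of $\{\rho>1/4\}$. The field is smooth where the factor is locally constant. Hence $u\in C^{1,1}(\R^3)$. It does not vanish in the tube, being close to $u_{\ep_0}$ there in the coordinates $\Xi_n$.

We have $W\neq0$, cf. \cite{Na}. Otherwise, testing $\nabla\cdot(u\otimes u-\frac12|u|^2\mathrm{Id})=0$ with $x$ would give $\int|u|^2=0$. After a rotation and multiplication of $u$ by a constant, we obtain any prescribed $u_\infty\neq0$.

Since $h\to0$ as $n\to\infty$, the profile $f=f_0+h$ is non-decreasing for large $n$, and $f'>0$ a.e. on $I_{\ep_0}\cap K_\gamma$. The support of $f$ in $N$ and the sets $\{f\geq k\}$, $0<k\leq k_0$, are concentric solid tori. The value of $s$ on the boundary of each of them lies in the support of $f'$, and hence in $K$. So $\Phi$ maps this boundary to a smooth invariant torus, $C^1$-close to a torus of $u_{\ep_0}$. The flow on it is conjugate to the linear flow $\mu^{-1}(1,s)$ with irrational $s$.

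The lift of each solid torus to the $n$-fold cover of $M$ consists of $p$ strands, which turn around the axis by the angle $2\pi n/p$. The map $\Xi_n$ closes this braid without further twisting. The image is a tube of type $T(p,n)$. This proves (i) and (ii).

A non-decreasing function takes only countably many values on intervals. For all other $k\in(0,k_0)$, the level set $f^{-1}(k)$ is the boundary of $\{f\geq k\}$. These level sets include the tori with $f'(s)>0$, and hence almost all tori with $s\in I_{\ep_0}\cap K_\gamma$. The support is contained in the solid torus bounded by $s=\min I_{\ep_0}$. By (2.11), the core inside $s=\max I_{\ep_0}$ occupies a fraction of it close to $\delta/2$ if $\ep_0$ is small. The set $I_{\ep_0}\setminus K_\gamma$ has measure $O(\gamma)$, $\nabla\Phi$ is close to $\nabla\Phi_*$, and $\Xi_n$ preserves volume. Choosing first $\ep_0$ and then $\gamma$ small, and finally $n_0$ large, we obtain (iii).
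\end{proof}

\begin{thebibliography}{99}

\bibitem{Abe} K. Abe, Existence of vortex rings in Beltrami flows, Comm. Math. Phys. 391 (2022); arXiv:2008.09345.

\bibitem{BFKK} I. B. Bernstein, E. A. Frieman, M. D. Kruskal, R. M. Kulsrud, An energy principle for hydromagnetic stability problems, Proc. Roy. Soc. London A 244 (1958).

\bibitem{BL} O. P. Bruno, P. Laurence, Existence of three-dimensional toroidal MHD equilibria with nonconstant pressure, Comm. Pure Appl. Math. 49 (1996).

\bibitem{CW} D. Cao, J. Wan, Co-rotating nearly parallel helical vortices with small cross-section in 3D incompressible Euler equations, arXiv:2511.05956.

\bibitem{CZ} D. Cao, W. Zhan, On the steady axisymmetric vortex rings for 3-D incompressible Euler flows, arXiv:2009.13210.

\bibitem{Ch} S. Chandrasekhar, On force-free magnetic fields, Proc. Nat. Acad. Sci. USA 42 (1956).

\bibitem{Chemin} J.-Y. Chemin, Perfect incompressible fluids, Oxford University Press, 1998.

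\bibitem{DDMW} J. D\'avila, M. del Pino, M. Musso, J. Wei, Travelling helices and the vortex filament conjecture in the incompressible Euler equations, arXiv:2007.00606.

\bibitem{ELP} A. Enciso, A. Luque, D. Peralta-Salas, MHD equilibria with nonconstant pressure in nondegenerate toroidal domains, arXiv:2104.08149.

\bibitem{EPP} A. Enciso, J. Pe\~nafiel-Tom\'as, D. Peralta-Salas, Counterexamples to Grad's conjecture of any knot type, arXiv:2611.21574.

\bibitem{EP15} A. Enciso, D. Peralta-Salas, Existence of knotted vortex tubes in steady Euler flows, Acta Math. 214 (2015).

\bibitem{EP16} A. Enciso, D. Peralta-Salas, Beltrami fields with a nonconstant proportionality factor are rare, Arch. Ration. Mech. Anal. 220 (2016).

\bibitem{Ga} P. R. Garabedian, Partial differential equations, Wiley, 1964.

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, Regularity of the moments of the solution of a transport equation, J. Funct. Anal. 76 (1988).

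\bibitem{GLT} J. G\'omez-Serrano, L. Liehr, M. A. Taylor, Counterexamples to Grad's conjecture, arXiv:2609.24739.

\bibitem{Grad} H. Grad, Toroidal containment of a plasma, Phys. Fluids 10 (1967).

\bibitem{GM} I. Guerra, M. Musso, Nearly parallel helical vortex filaments in the three dimensional Euler equations, arXiv:2502.01470.

\bibitem{JOKF} J. L. Johnson, C. R. Oberman, R. M. Kulsrud, E. A. Frieman, Some stable hydromagnetic equilibria, Phys. Fluids 1 (1958).

\bibitem{KMD} R. Klein, A. J. Majda, K. Damodaran, Simplified equations for the interaction of nearly parallel vortex filaments, J. Fluid Mech. 288 (1995).

\bibitem{KH} B. F. Kraus, S. R. Hudson, Theory and discretization of ideal magnetohydrodynamic equilibria with fractal pressure profiles, Phys. Plasmas 24 (2017).

\bibitem{La} M. Landreman, Analytic toroidal 3D MHD equilibria and steady Euler flows with invariant surfaces, arXiv:2609.26742.

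\bibitem{LGJV} R. de la Llave, A. Gonz\'alez, \`A. Jorba, J. Villanueva, KAM theory without action-angle variables, Nonlinearity 18 (2005).

\bibitem{Lu} S. Lundquist, Magneto-hydrostatic fields, Ark. Fys. 2 (1950).

\bibitem{Na} N. Nadirashvili, Liouville theorem for Beltrami flow, Geom. Funct. Anal. 24 (2014).

\bibitem{RS} R.-O. Radu, N. Stevenson, Smooth and swirling steady vortex rings near the Hill--Norbury family, arXiv:2609.22513.

\bibitem{Thomson} J. J. Thomson, A treatise on the motion of vortex rings, Macmillan, 1883.

\bibitem{Kelvin} W. Thomson (Lord Kelvin), Vortex statics, Proc. Roy. Soc. Edinburgh 9 (1875).

\bibitem{Tu} B. Turkington, Vortex rings with swirl: axisymmetric solutions of the Euler equations with nonzero helicity, SIAM J. Math. Anal. 20 (1989).

\bibitem{Ze} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems I, Comm. Pure Appl. Math. 28 (1975).

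\end{thebibliography}

\end{document}
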